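\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Hout}{H_{\mathrm{out}}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[No phase transition in the plane]{The planar quantum Heisenberg ferromagnet has no phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that at every positive temperature, zero field included, the quantum Heisenberg ferromagnet on $\Z^2$ has a real analytic free energy, and all its truncated correlations decay exponentially. The proof combines a Gershgorin theorem for Lee--Yang zeros with an operator inequality. The inequality holds for every planar finite range quantum system with $SU(2)$ symmetry, including frustrated and fermionic ones, and gives exponential decay of spin correlations for all of them.
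\end{abstract}
\maketitle

\section{Introduction}

Put a marble on each vertex of a finite graph, and let each edge swap its two marbles at the rings of a Poisson clock. This is the interchange process. T\'oth \cite{T93} showed that if the permutation at time $t$ is weighted by $2$ to the number of its cycles, one obtains the quantum Heisenberg ferromagnet. Time becomes inverse temperature and large cycles become magnetisation. Alon and Kozma \cite{AK} proved an operator inequality comparing a general graph with the complete one, and deduced magnetisation at a time governed by the mixing time. The graphs that motivate the subject are boxes in $\Z^2$ and $\Z^3$, where one wants $t$ to stay fixed as the box grows. In $\Z^3$ spontaneous magnetisation was recently established in \cite{Oa}. Our subject is $\Z^2$.

Mermin and Wagner \cite{MW} proved that there is no magnetisation in the plane. In the same year Stanley and Kaplan \cite{SK} suggested that there might be a phase transition nonetheless. Since the work of Polyakov \cite{P75} the prediction has been that there is none. The rigorous bounds on spin correlations in \cite{KT,BFU}, which adapt the method of \cite{MS}, are power laws. They use only rotations around one axis, and so cannot distinguish the model from the XY model. For classical nearest neighbour $O(n)$ models, $n\ge3$, exponential decay was recently proved in \cite{Ob} and \cite{DHY}; see also \cite{Os} for faster than polynomial decay in the classical $\R P^2$ model.

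We prove two things. The first (theorem \ref{thm:decay}) is that in \emph{any} planar finite range quantum system with $SU(2)$ symmetry, at any positive temperature and under any boundary conditions, correlations of observables with no invariant component decay exponentially. No assumption is made on the signs or the form of the interaction. Such a result says nothing about invariant observables like the energy, and in this generality it should not: classical planar models with $O(3)$ symmetry can have first order transitions \cite{ES}. The second result (theorem \ref{thm:analytic}) is that for the ferromagnet, with any spin, nothing else happens either. The free energy is real analytic in the temperature and the field, and all truncated correlations decay exponentially.

The first result comes from an operator inequality, which says that twisting the interaction slowly costs almost nothing. The physical mechanism is Polyakov's: a slow twist around one axis can be imitated by a commutator of fast rotations around the other two. We make one such imitation for each wavelength. In the plane their errors are bounded, and errors at very different wavelengths are nearly orthogonal, so the average is nearly exact. We claim no priority for this mechanism in the classical setting, though no result of \cite{Ob,DHY,Os} is used. The second result needs one more idea, a lower bound on the distance to the first Lee--Yang zero in terms of the two point function alone (lemma \ref{lem:gersh}).

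\section{The main estimate}

Throughout, $G=SU(2)$ and $T^1,T^2,T^3$ is an orthonormal basis of its Lie algebra $\g$, with $[T^\mu,T^\nu]=T^\kappa$ for cyclic $(\mu,\nu,\kappa)$. Balls in $\Z^2$ are denoted by $B(x,r)$.

\begin{defn*}
Let $K\ge1$. A \emph{$K$-system} consists of a finite dimensional Hilbert space $\mathcal H$ and the following data.
\begin{enumerate}
\item Unital $*$-algebras $\mathcal A_E$ of operators on $\mathcal H$, for $E\subset\Z^2$, which increase with $E$ and commute for disjoint sets. Elements of $\mathcal A_E$ are \emph{supported} in $E$.
\item For each $x$, a unitary representation $g\mapsto g^{(x)}\in\mathcal A_{\{x\}}$ of $G$, whose derivative satisfies $\|\eta^{(x)}\|\le K|\eta|$ for $\eta\in\g$.
\item For each $x$, a self-adjoint $H_x$ supported in $B(x,K)$, with $\|H_x\|\le K$, which commutes with $\prod_yg^{(y)}$ for all $g\in G$.
\end{enumerate}
For all but finitely many $x$ the representation is trivial and $H_x=0$.
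\end{defn*}

The Hamiltonian is $\sum_xH_x+\Hout$. The boundary condition $\Hout$ is an arbitrary self-adjoint operator supported far from the region of interest. The inverse temperature is absorbed into $K$.

For $g:\Z^2\to G$ and $\xi:\Z^2\to\g$ write $\hat g=\prod_xg_x^{(x)}$ and $\hat\xi=\sum_x\xi_x^{(x)}$. Given elements $u_{xy}\in G$ for $y\in B(x,K)$, let $H_x^u$ be $H_x$ conjugated by $\prod_yu_{xy}^{(y)}$. The invariance of $H_x$ gives
\begin{equation}\label{eq:gauge}
\hat gH_x^u\hat g^{-1}=H_x^{u'},\qquad u'_{xy}=g_yu_{xy}g_x^{-1}.
\end{equation}
Let $L$ be a large integer and place the site $x$ at $\bar x=(x+(\frac12,\frac12))/L\in\R^2$. For a connection $A$, i.e.\ a smooth $\g$-valued 1-form on $\R^2$, let $u_{xy}$ be parallel transport along the segment from $\bar x$ to $\bar y$. Thus $u_{xy}=1-A(\bar x)(y-x)/L+O(L^{-2})$, and the covariant derivative is $D\xi=d\xi+[A,\xi]$. Put
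\[
H^A=\sum_xH_x^u+\Hout.
\]

Our inequality lives on the space $\K$ of operators on $\mathcal H$, with the Hilbert--Schmidt inner product. An operator on $\K$ is supported in $E$ if it lies in the algebra generated by left and right multiplications by $\mathcal A_E$. A Hamiltonian $H$ gives a vector $\psi=e^{-H/2}\in\K$. For self-adjoint $W$ define a self-adjoint operator $\J(W)=\J_H(W)$ on $\K$ by
\[
\J(W)v=-\tfrac14(\tilde Wv+v\tilde W),\qquad
\tilde W=\frac4\pi\int_\R e^{itH}We^{-itH}\log\coth(\pi|t|)\,dt.
\]
The kernel has Fourier transform $\tanh(s/4)/(s/4)$, so comparing matrix entries in an eigenbasis of $H$ gives Hastings' formula \cite{H07}:
\begin{equation}\label{eq:hastings}
\frac d{ds}\Big|_{s=0}e^{-(H+sW)/2}=\J(W)\psi.
\end{equation}
For $\xi:\Z^2\to\g$ define
\[
X(\xi)v=[\hat\xi,v],\qquad P(\xi)=\J([\hat\xi,H]),\qquad a(\xi)=P(\xi)-X(\xi),
\]
and $a_x^\mu=a(\mathbf 1_xT^\mu)$. Then $X$ is skew-adjoint, $P$ is self-adjoint, and $[X(\xi),X(\xi')]=X([\xi,\xi'])$. Applying (\ref{eq:hastings}) to conjugation by $e^{s\hat\xi}$ shows that $a(\xi)\psi=0$.

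Let $D_r$ be the disc of radius $r$ around some fixed point of $\R^2$. For a site $x$ we write $x\in D_r$ if $\bar x\in D_r$.

\begin{thm}\label{thm:main}
For all $K$, $M$ and $\delta>0$, the following holds once $L$ is sufficiently large. Take a $K$-system with $\Hout$ supported outside $D_6$. Let $A$ and $\omega$ be $\g$-valued 1-forms of norm at most $M$ in $C^2(D_6)$, with $\omega=0$ outside $D_1$. Let $H=H^A$ and $\dot H=\frac d{ds}|_{s=0}H^{A+s\omega}$. Then
\begin{equation}\label{eq:main}
\J(\dot H)\le\delta+L^{20}\N,\qquad\text{where }\N=\sum_{x\in D_3}\sum_\mu(a_x^\mu)^*a_x^\mu.
\end{equation}
\end{thm}

The trivial bound on the left hand side is $CL$. The theorem says that it is almost zero on the kernel of $\N$.

Before the proof we recall the Lieb--Robinson bound \cite{LR}, whose proof uses only that operators with disjoint supports commute (see \cite{NSY} for fermions). Let $W$ be supported in $B(x,K)$ and $\Hout$ outside $B(x,r+K)$. Then deleting from $H$ everything except the terms indexed by $B(x,r)$ changes $e^{itH}We^{-itH}$ by at most $Ce^{C|t|-cr}\|W\|$. The kernel in $\J$ is integrable and decays exponentially. So by Duhamel's formula, two such Hamiltonians with terms $H_z$ and $H'_z$ satisfy
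\begin{equation}\label{eq:LR}
\|\J_H(W)-\J_{H'}(W)\|\le C\|W\|\Big(e^{-cr}+\sum_{z\in B(x,r)}\|H_z-H'_z\|\Big).
\end{equation}

We now fix the setting for the rest of the section. Constants $c,C$ may depend on $K$ and $M$. An error $o(1)$ tends to $0$ as $L\to\infty$ with the other numerical parameters fixed, uniformly in everything else. By (\ref{eq:LR}), deleting $\Hout$ and all $H_x$ with $x\notin D_5$ changes both sides of (\ref{eq:main}) by $o(1)$, so we assume these are absent. Since $\|\J(\dot H)\|\le CL$, it suffices to test (\ref{eq:main}) on unit vectors $\phi$ with $\av{\phi,\N\phi}\le L^{-18}$. Fix such a $\phi$ and write $\av Q=\av{\phi,Q\phi}$. Then
\begin{equation}\label{eq:phi}
\|a_x^\mu\phi\|\le L^{-9}\qquad\forall x\in D_3.
\end{equation}
Define the currents
\[
j_{xy}(\eta)=\J([\eta^{(y)},H_x^u]),\qquad
J(\omega)=\frac1L\sum_{x,y}j_{xy}\big(\omega(\bar x)(y-x)\big),
\]
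with $y$ ranging over $B(x,K)$. By the invariance of $H_x$,
\begin{equation}\label{eq:P}
P(\xi)=\sum_{x,y}j_{xy}\big(\xi_y-\Ad(u_{xy})\xi_x\big).
\end{equation}
A superscript $\circ$ marks the same operators for $A=0$. By (\ref{eq:LR}), $j_{xy}=j^\circ_{xy}+o(1)$ and $a_x^\mu=a_x^{\circ\mu}+o(1)$. For a constant function $\eta\in\g$, global symmetry gives
\begin{equation}\label{eq:cov}
\begin{gathered}
a^\circ(\eta)=-X(\eta),\qquad[X(\eta),a^\circ(\xi)]=a^\circ([\eta,\xi]),\\
[X(\eta),j^\circ_{xy}(\eta')]=j^\circ_{xy}([\eta,\eta']).
\end{gathered}
\end{equation}

Call $Q$ \emph{localised at $x$} if $\|Q\|\le C$ and, for every $r$, it is within $Ce^{-cr}$ of an operator supported in $B(x,r)$. By (\ref{eq:LR}) this holds for $j_{xy}(T^\mu)$, $a_x^\mu$ and their $\circ$ versions. If $Q,Q',Q''$ are localised at $x,y,z$ then
\[
\|[Q',Q]\|\le Ce^{-c|y-x|},\qquad\|[Q'',[Q',Q]]\|\le Ce^{-c|y-x|-c|z-x|}.
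\]
Hence in a sum of such commutators over $y$ and $z$, with polynomial weights, we may replace each operator by a localised one at distance $o(1)$, at a total cost of $o(1)$. We use this repeatedly.

\begin{lem}\label{lem:apriori}
Let $x\in D_2$.
\begin{enumerate}
\item If $Q$ is localised at $x$ then $\av{[X(T^\mu),Q]}=o(1)$. In particular $\av{j_{xy}(T^\mu)}=o(1)$.
\item If $f,f':\Z^2\to\R$ are supported in $B(x,3\ell)$ and are $\frac1\ell$-Lipschitz, then $\|a(fT^\mu)^*a(f'T^\nu)^*\phi\|\le C+o(1)$, with $C$ independent of $\ell\ge1$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:key}
If $\xi:\R^2\to\g$ is supported in $D_{3/2}$ and $\|\xi\|_{C^2}\le C$, then $\av{J([\xi,D\xi])}\le o(1)$.
\end{lem}

\begin{proof}[Proof of theorem \ref{thm:main}]
We have $\J(\dot H)=\sum j_{xy}(\dot u_{xy}u_{xy}^{-1})$. Only $x\in D_2$ contribute, and $\dot u_{xy}u_{xy}^{-1}=-\omega(\bar x)(y-x)/L+O(L^{-2})$. By clause 1 of lemma \ref{lem:apriori}, $\av{\J(\dot H)}=\av{J(-\omega)}+o(1)$. By lemma \ref{lem:key} it now suffices to write $-\omega$ as a sum of twelve forms $q(\xi):=[\xi,D\xi]$.

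Let $p_1,p_2$ be the coordinates of $\R^2$. For cyclic $(\mu,\nu,\kappa)$ and $i=1,2$ put $\xi_{\kappa i}^\pm=\cos(kp_i)T^\mu\pm\sin(kp_i)T^\nu$. Then $q(\xi^\pm_{\kappa i})=\pm kT^\kappa dp_i+O(M)$. So if $k=k(M)$ is large, the pointwise linear system
\[
-\omega=\sum_{\kappa,i}\Big((1+s_{\kappa i})q(\xi_{\kappa i}^+)+(1-s_{\kappa i})q(\xi_{\kappa i}^-)\Big)
\]
has a unique solution on $D_2$, with $|s_{\kappa i}|\le\frac12$ and $\|s_{\kappa i}\|_{C^2}\le C$. Let $\chi$ be smooth, equal to $1$ on $D_1$ and supported in $D_{3/2}$. For scalar $f$ we have $q(f\xi)=f^2q(\xi)$, because $[\xi,\xi]=0$. Hence
\[
-\omega=-\chi^2\omega=\sum_{\kappa,i,\pm}q\big(\chi\sqrt{1\pm s_{\kappa i}}\,\xi_{\kappa i}^\pm\big).\qedhere
\]
\end{proof}

The proof of lemma \ref{lem:apriori} is where the dimension matters.

\begin{proof}[Proof of lemma \ref{lem:apriori}]
Let $\mathcal E(f)=\sum_{y\sim z}(f(y)-f(z))^2$. By (\ref{eq:cov}), $j^\circ_{yy'}(T^\mu)$ commutes with $X(T^\mu)$, so
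\[
\|[j^\circ_{yy'}(T^\mu),X(fT^\mu)]\|\le C\sum_z|f(z)-f(y)|e^{-c|z-y|}.
\]
With (\ref{eq:P}) and Cauchy--Schwarz this gives the first of the bounds
\begin{equation}\label{eq:comm}
\begin{aligned}
\|[P^\circ(fT^\mu),X(fT^\mu)]\|&\le C\mathcal E(f),\\
\|[P^\circ(fT^\mu),P^\circ(f'T^\nu)]\|&\le C\sqrt{\mathcal E(f)\mathcal E(f')}.
\end{aligned}
\end{equation}
The second follows in the same way from localisation. Next, for any $\xi$ and any vector $v$, with or without the superscript $\circ$,
\begin{equation}\label{eq:square}
\|X(\xi)v\|^2+\|P(\xi)v\|^2=\|a(\xi)v\|^2+\av{v,[P(\xi),X(\xi)]v}.
\end{equation}
If $f$ is bounded and supported within a fixed distance of $x$, then $a^\circ(fT^\mu)\phi=o(1)$ by (\ref{eq:phi}). So
\begin{equation}\label{eq:one}
\|X(fT^\mu)\phi\|^2+\|P^\circ(fT^\mu)\phi\|^2\le C\mathcal E(f)+o(1).
\end{equation}

For clause 1, fix $r$. Since $\Z^2$ is recurrent there is a finitely supported $f:\Z^2\to[0,1]$, equal to $1$ on $B(x,r)$, with $\mathcal E(f)\le r^{-2}$. Then
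\[
|\av{[X(T^\mu),Q]}|\le Ce^{-cr}+2\|Q\|\,\|X(fT^\mu)\phi\|\le C/r+o(1),
\]
and $r$ was arbitrary. The claim about $j_{xy}$ follows from (\ref{eq:cov}).

In clause 2 the functions $f$, $f'$, $ff'$ and $f^2f'$ all have $\mathcal E\le C$. Write $X,P$ for $X(fT^\mu),P^\circ(fT^\mu)$, and $X',P'$ likewise. Since $P'\phi=X'\phi+o(1)$, the vector to be bounded is $2XX'\phi+2PP'\phi+o(1)$. Let $(Z,Z')$ be either $(X,X')$ or $(P,P')$, and let $L$ be large. We have $(P-X)Z\phi=[P,X]\phi+o(1)$. So (\ref{eq:comm}), (\ref{eq:one}) and (\ref{eq:square}) with $v=Z\phi$ give $\|Z^2\phi\|\le C$. Similarly $\|Z'^2\phi\|\le C$. Put $W=[Z,Z']$. From $Z^2Z'=Z'Z^2+ZW+WZ$ we get
\[
\|ZZ'\phi\|^2\le\|Z'^2\phi\|\,\|Z^2\phi\|+\|ZZ'\phi\|\,\|W\phi\|+|\av{Z'\phi,WZ\phi}|.
\]
For $(P,P')$ we have $\|W\|\le C$ by (\ref{eq:comm}). For $(X,X')$ write $WZ=ZW-[Z,W]$, and bound $W\phi$ and $[Z,W]\phi$ by (\ref{eq:one}) applied to $ff'$ and $f^2f'$. In both cases $\|ZZ'\phi\|^2\le C+C\|ZZ'\phi\|$.
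\end{proof}

\begin{proof}[Proof of lemma \ref{lem:key}]
Put $\xi_x=\xi(\bar x)$ and $P=P(\xi)$. Let $w_x=D\xi(\bar x)$, a linear map $\R^2\to\g$ with components $w_x^\kappa$, and let $\lambda_x(z)=w_x(z-x)$. The arguments in (\ref{eq:P}) are $\eta_{xy}=\lambda_x(y)/L+O(L^{-2})$. So
\[
P=\frac1L\sum_{x\in D_2}\pi_x,\qquad\pi_x:=L\sum_yj_{xy}(\eta_{xy})=\sum_yj^\circ_{xy}(\lambda_x(y))+o(1).
\]
For $Q$ localised at $x$ put $\partial_xQ=[a^\circ(\lambda_x),Q]$, and let
\[
\Theta=\frac1{L^2}\sum_{x\in D_2}\re\av{\partial_x\pi_x}=-\frac1{L^2}\sum_{x\in D_2}\av{[X(\lambda_x),\pi_x]}.
\]
The two expressions agree because $[P^\circ(\lambda_x),\pi_x]$ is skew-adjoint. Note that $|\Theta|\le C$. The lemma follows from
\begin{align}
2\|P\phi\|^2&=\Theta-\av{J([\xi,D\xi])}+o(1),\label{eq:ward}\\
2\|P\phi\|^2&\ge\Theta-o(1).\label{eq:lower}
\end{align}

\emph{Proof of (\ref{eq:ward}).} We have $\|a(\xi)\phi\|\le CL^{-7}$ and $\|P\|\le CL$. So (\ref{eq:square}) gives $2\|P\phi\|^2=-\av{[X(\xi),P]}+o(1)$. Fix $x$, let $\gamma_z$ be parallel transport along the segment from $\bar x$ to $\bar z$, and let $\zeta_z=\Ad(\gamma_z)\xi_x$. Then $\xi_z-\zeta_z=\lambda_x(z)/L+O(|z-x|^2/L^2)$, so
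\begin{equation}\label{eq:part1}
[X(\xi-\zeta),\pi_x]=L^{-1}[X(\lambda_x),\pi_x]+O(L^{-2}).
\end{equation}
Let $j'$ be the currents of $\hat\gamma H^\circ\hat\gamma^{-1}$. Conjugating (\ref{eq:cov}) gives $[X(\zeta),j'_{xy}(\eta)]=j'_{xy}([\zeta_y,\eta])$. The curvature of $A$ is bounded, so $u_{zz'}=\gamma_{z'}\gamma_z^{-1}+O((1+|z-x|)/L^2)$. By (\ref{eq:gauge}), and (\ref{eq:LR}) with $r=\log^2L$, we get $j_{xy}-j'_{xy}=O(L^{-2}\log^CL)$. Both are localised at $x$, so the commutator of their difference with $X(\zeta)$ obeys a bound of the same form. Thus
\begin{equation}\label{eq:part2}
[X(\zeta),\pi_x]=L\sum_yj_{xy}([\zeta_y,\eta_{xy}])+O(L^{-2}\log^CL).
\end{equation}
Finally $[\zeta_y,\eta_{xy}]=[\xi,D\xi](\bar x)(y-x)/L+O(L^{-2})$. Add (\ref{eq:part1}) and (\ref{eq:part2}), divide by $L$, take expectations and sum over $x$. The last $O(L^{-2})$ contributes $o(1)$ by clause 1 of lemma \ref{lem:apriori}, and we get (\ref{eq:ward}).

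\emph{The test vectors.} For $\ell\ge1$ let $f(v)=\min(1,(3-|v|/\ell)^+)$, $f'(v)=(1-|v|/\ell)^+$ and $\sigma=\sum_vf'(v)\ge c\ell^2$. Define
\[
Y_x^\ell=\frac1\sigma\sum_{(\mu,\nu,\kappa)}\sum_{y,z}f(y-x)f'(z-x)\,w_x^\kappa(z-y)\,(a_y^\mu)^*(a_z^\nu)^*,
\]
the first sum being over cyclic triples, and $Y^\ell=L^{-1}\sum_xY_x^\ell$. By (\ref{eq:phi}), $\|(Y_x^\ell)^*\phi\|\le C_\ell L^{-9}$.

Writing $z-y=(z-x)-(y-x)$ and using clause 2 of lemma \ref{lem:apriori} gives $\|Y_x^\ell\phi\|\le C/\ell+o(1)$. We use this to bound $\av{Y_x^\ell\phi,Y_{x'}^\ell\phi}$ for the $O(\ell^2)$ sites $x'$ within distance $7\ell$ of $x$. For the other $x'$ this inner product equals $\av{[(Y_x^\ell)^*,Y_{x'}^\ell]}+O_\ell(L^{-9})$, and the commutator has norm at most $Ce^{-c|x-x'|}$ uniformly in $\ell$. Hence
\begin{equation}\label{eq:bounded}
\|Y^\ell\phi\|^2\le C+o(1),\qquad C\text{ independent of }\ell.
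\end{equation}

We claim that for $Q$ localised at $x\in D_2$,
\begin{equation}\label{eq:star}
L\av{Y^\ell\phi,Q\phi}=\av{\partial_xQ}+O(e^{-c\ell})+o(1),
\end{equation}
where the implied constant depends on the localisation constants of $Q$. By (\ref{eq:phi}), $\av{a_z^\nu a_y^\mu Q}=\av{[a_z^\nu,[a_y^\mu,Q]]}+O(L^{-9})$. So the left hand side, $\sum_{x'}\av{(Y_{x'}^\ell)^*Q}$, is a sum of double commutators up to $o(1)$. In it we may replace $a$ by $a^\circ$ and $w_{x'}$ by $w_x$. The sum over $x'$ then produces the factor $\sigma^{-1}\sum_{x'}f(y-x')f'(z-x')$. This lies in $[0,1]$ and equals $1$ when $|y-z|\le\ell$, so we may drop it at a cost of $O(e^{-c\ell})$. For each cyclic triple we are left with the expectation of
\begin{align*}
\sum_{y,z}&\big(\lambda_x^\kappa(z)-\lambda_x^\kappa(y)\big)[a_z^{\circ\nu},[a_y^{\circ\mu},Q]]\\
&=-[a^\circ(\lambda_x^\kappa T^\nu),[X(T^\mu),Q]]+[X(T^\nu),[a^\circ(\lambda_x^\kappa T^\mu),Q]]\\
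&=[a^\circ(\lambda_x^\kappa T^\kappa),Q]-[X(T^\mu),[a^\circ(\lambda_x^\kappa T^\nu),Q]]+[X(T^\nu),[a^\circ(\lambda_x^\kappa T^\mu),Q]],
\end{align*}
where we used (\ref{eq:cov}) and the Jacobi identity. The last two terms have expectation $o(1)$ by clause 1 of lemma \ref{lem:apriori}. Summing over the triples proves (\ref{eq:star}).

\emph{Proof of (\ref{eq:lower}).} Taking $Q=\pi_x$ in (\ref{eq:star}) and summing over $x$ gives
\begin{equation}\label{eq:YP}
\re\av{Y^\ell\phi,P\phi}=\Theta+O(e^{-c\ell})+o(1).
\end{equation}
Next take $Q=Y_x^m$. Both $a_z^{\circ\mu}\phi$, for $z\in D_3$, and $(Y_x^m)^*\phi$ are $o(1)$. Therefore $\av{[a^\circ(\lambda_x)^*,Y_x^m]}=o(1)$. Since $a^\circ+a^{\circ*}=2P^\circ$,
\begin{align*}
\av{\partial_xY_x^m}&=2\av{[P^\circ(\lambda_x),Y_x^m]}+o(1)\\
&=2\sum_{x'}\av{[\pi_{x'},Y_x^m]}+o(1)=2L\av{P\phi,Y_x^m\phi}+o(1).
\end{align*}
The second equality is (\ref{eq:P}), and the third uses $\|(Y_x^m)^*\phi\|\le C_mL^{-9}$. Summing (\ref{eq:star}) over $x$ and using (\ref{eq:YP}) we get
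\begin{equation}\label{eq:YY}
\re\av{Y^\ell\phi,Y^m\phi}=2\Theta+O(e^{-cm})+O_m(e^{-c\ell})+o(1).
\end{equation}
Given $N$, choose $\ell_1<\dots<\ell_N$, independently of $L$, so large and so far apart that the $O$ terms in (\ref{eq:YP}) and (\ref{eq:YY}) are at most $1/N$ (in the latter, for $\ell>m$). Let $Y=\frac1N\sum_iY^{\ell_i}$. By (\ref{eq:bounded}) and (\ref{eq:YY}), $\|Y\phi\|^2\le2\Theta+C/N+o(1)$. Hence
\[
4\|P\phi\|^2\ge4\re\av{Y\phi,P\phi}-\|Y\phi\|^2\ge2\Theta-C/N-o(1).
\]
Since $N$ was arbitrary, (\ref{eq:lower}) follows.
\end{proof}

\section{Corollaries}

\subsection{Decay of correlations}

\begin{thm}\label{thm:decay}
Let $H=\sum H_x+\Hout$ be the Hamiltonian of a $K$-system. Let $O$ be supported in $B(0,k)$, and assume that its average under conjugation by $\prod_yg^{(y)}$, $g\in G$, is zero. If $\Hout$ and $O'$ are supported outside $B(0,n)$, then
\[
\frac{|\tr(OO'e^{-H})|}{\tr e^{-H}}\le C\|O\|\,\|O'\|e^{-cn},
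\]
where $c>0$ depends only on $K$, and $C$ only on $K$ and $k$.
\end{thm}

The plan is to twist the interaction by independent uniform elements of $G$ on the links of a coarse lattice. A circuit of such links around $O$ kills the correlation exactly, as in Elitzur's theorem \cite{E75}. By theorem \ref{thm:main} each link can be twisted with a small error. We first turn a coarse twist into a smooth connection, in the manner of L\"uscher \cite{L82}.

The \emph{cells} are the unit squares of $\R^2$ with integer corners. A \emph{link} is a pair of adjacent cells. We identify a link $b$ with the midpoint of the common side, and write $D_r(b)$ for discs around it. A \emph{configuration} $U$ assigns $U_{vv'}=U_{v'v}^{-1}\in G$ to each link. It is \emph{regular} if the holonomy around each corner differs from $-1$. A function $g$ from cells to $G$ acts by $U^g_{vv'}=g_{v'}U_{vv'}g_v^{-1}$.

Let $U$ be regular. Gluing trivial bundles over the cells by $U$ gives a flat bundle over the plane minus the corners. Around a corner, in polar coordinates and a suitable trivialisation, the connection is $\eta\,d\vartheta$, where $\eta$ is the unique shortest element of $\g$ for which $e^{-2\pi\eta}$ is the holonomy. Multiply it by a fixed smooth radial function which is $0$ near the corner and $1$ beyond distance $\frac18$. This modification does not depend on the trivialisation. The result is a smooth connection over $\R^2$ whose curvature has covariant derivatives of each order bounded uniformly in $U$. Define $u_{xy}$ by parallel transport, using at each site the trivialisation of its cell, and put
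\[
H_U=\sum_xH_x^u+\Hout,\qquad\psi_U=e^{-H_U/2},\qquad\av Q_U=\av{\psi_U,Q\psi_U}.
\]
Note that $\av\cdot_U$ is not normalised, and that $H_1=H$.

Let $\mathbb D$ be the disc of radius $n/L-1$ around $0$, so that $\Hout$ and $O'$ are supported outside it. Let $\mathcal G$ be the group of functions $g$ from cells to $G$ which equal $1$ on all cells not contained in $\mathbb D$. We regard them also as functions on sites. For any $g:\Z^2\to G$ let $R_gv=\hat gv\hat g^{-1}$, and for an operator $Q$ on $\K$ let $Q^g=R_gQR_g^{-1}$. By (\ref{eq:gauge}), $\av{Q^g}_{U^g}=\av Q_U$ for $g\in\mathcal G$.

\begin{lem}\label{lem:step}
For every $\epsilon>0$ there is $L=L(K,\epsilon)$ with the following property. Let $b$ be a link with $D_6(b)\subset\mathbb D$, let $U$ be regular, and let $U'$ be $U$ with $U_b$ replaced by a Haar distributed element. Then $\|\psi_{U'}\|\le2\|\psi_U\|$ almost surely. Further, there are linear maps $\cS_{b,r,U}$, $r=6,7,\dotsc$, measurable in $U$ and zero for large $r$, such that for every operator $Q$ on $\K$:
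\begin{enumerate}
\item $\av Q_U=\mathbb E\av Q_{U'}+\sum_r\av{\cS_{b,r,U}Q}_U$.
\item If $Q$ is supported outside $D_6(b)$ then $\|\cS_{b,r,U}Q\|\le\epsilon^r\|Q\|$.
\item If $D_r(b)\subset\mathbb D$ then $\cS_{b,r,U}$ adds at most $D_r(b)$ to the support, and depends only on the values of $U$ in $D_{r+2}(b)$.
\item $\cS_{b,r,U^g}(Q^g)=(\cS_{b,r,U}Q)^g$ for $g\in\mathcal G$.
\end{enumerate}
\end{lem}

\begin{proof}
Almost surely $U'$ is regular. Centre the discs at $b$. Trivialise the bundles of $U$ and $U'$ by parallel transport along rays from $b$. By the curvature bounds, the resulting forms $A$ and $A'$ are bounded in $C^3(D_6)$ by an absolute constant. Outside $D_{3/4}$ the two bundles with connection are the same, so there the two trivialisations differ by a $G$-valued function. This function is constant along rays, so it is a loop in $G=S^3$, and it is bounded in $C^3$. A loop of bounded length misses a ball of definite radius, which we may take from a fixed finite list. By stereographic projection, the function extends from the complement of $D_1$ to the whole plane with bounded $C^3$ norm. Change the second trivialisation by this extension.

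Now $\omega=A'-A$ vanishes outside $D_1$. There are $g,g':\Z^2\to G$, equal outside $D_1$, with $\hat gH_U\hat g^{-1}=H^A$ and $\hat g'H_{U'}\hat g'^{-1}=H^{A'}$. Both have the boundary term $\hat g\Hout\hat g^{-1}$.

Let $H(s)=H^{A+s\omega}$ and $\psi(s)=e^{-H(s)/2}$. By (\ref{eq:hastings}), and since $\N(s)\psi(s)=0$,
\[
\dot\psi(s)=\big(\J_{H(s)}(\dot H(s))-L^{20}\N(s)\big)\psi(s).
\]
Fix a small $\delta>0$. By theorem \ref{thm:main}, for large $L$ the self-adjoint operator in brackets is at most $\delta$. So the solution operator of this equation from $s=0$ to $s=1$ has norm at most $e^\delta$. Composing it with $R_g$ and $R_{g'}^{-1}$, and doing the same for the reversed path, we get operators with
\[
V\psi_U=\psi_{U'},\qquad V'\psi_{U'}=\psi_U,\qquad\|V\|,\|V'\|\le e^\delta.
\]
This proves the first claim.

Let $W=1-V'V$ and $\Pi=(1+\delta^{-2}W^*W)^{-1}$. Then $\Pi\psi_U=\psi_U$, $\|\Pi\|\le1$ and $\|W\Pi\|\le\delta$. For a unit vector $v$ we get $e^{-\delta}(\|\Pi v\|-\delta)\le\|V\Pi v\|\le e^\delta\|\Pi v\|$, and so
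\begin{equation}\label{eq:isometry}
\|\Pi(1-V^*V)\Pi\|\le C\delta.
\end{equation}
Put $\cR Q=\mathbb E[\Pi(Q-V^*QV)\Pi]$. Then $\av{\cR Q}_U=\av Q_U-\mathbb E\av Q_{U'}$.

If $D_r\subset\mathbb D$, define $V_r,V'_r,\Pi_r,\cR_r$ in the same way after deleting $\Hout$ and all $H_x$ with $B(x,K)\not\subset D_r$. Otherwise put $\cR_r=\cR$. The truncated system is again a $K$-system, so the norm bounds and (\ref{eq:isometry}) still hold. The truncated operators are supported in $D_r$ and depend only on the links in $D_{r+2}$. By (\ref{eq:LR}), Duhamel's formula and the resolvent identity,
\[
\|\cR_rQ-\cR Q\|\le C\delta^{-2}L^Ce^{-cLr}\|Q\|.
\]
If $Q$ is supported outside $D_6$ then it commutes with $V_6$, $V_6^*$ and $\Pi_6$, so $\|\cR_6Q\|\le C\delta\|Q\|$ by (\ref{eq:isometry}). Hence $\cS_{b,6,U}=\cR_6$ and $\cS_{b,r,U}=\cR_r-\cR_{r-1}$ for $r>6$ satisfy clauses 1--3, if we take first $\delta$ small and then $L$ large. To get clause 4, replace $\cS_{b,r,U}Q$ by the average over $g\in\mathcal G$ of $(\cS_{b,r,U^g}(Q^g))^{g^{-1}}$. This preserves the other clauses.
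\end{proof}

\begin{proof}[Proof of theorem \ref{thm:decay}]
Let $\epsilon$ be a small absolute constant and take $L$ from lemma \ref{lem:step}. Let $Q_0$ be left multiplication by $OO'$, so that $\tr(OO'e^{-H})=\av{Q_0}_1$. We expand this into terms of the form
\begin{equation}\label{eq:term}
\mathbb E\av{\cS_{b_j,r_j,U}\dotsb\cS_{b_1,r_1,U}Q_0}_U,
\end{equation}
where $U$ is independent and Haar on a set of \emph{averaged} links, and is $1$ elsewhere. Each term carries a set of cells $\Sigma$. We start with $j=0$, no averaged links, and $\Sigma$ the smallest rectangle of cells containing the $10$-neighbourhood of $\{\bar x:x\in B(0,k)\}$.

Call a term \emph{long} if $\Sigma$ comes within distance $10$ of the complement of $\mathbb D$. Call it \emph{closed} if it is not long and all links on the boundary of $\Sigma$ are averaged. If a term is neither, let $b$ be the first boundary link, in some fixed order, that is not averaged. Apply clause 1 of lemma \ref{lem:step} at $b$. In one of the resulting terms $b$ becomes averaged. In each of the others a factor $\cS_{b,r,U}$ is added, and we add to $\Sigma$ the smallest rectangle of cells containing $D_{r+10}(b)$. By clause 3 and the choice of these margins, the operator to which clause 1 is applied is supported outside $D_6(b)$ and does not depend on $U_b$. So the new terms have the form (\ref{eq:term}), and clause 2 applies at every step. No link is examined twice, so eventually all terms are closed or long.

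Closed terms vanish. Indeed, let $g\in\mathcal G$ be constant on $\Sigma$ and $1$ elsewhere. It conjugates the links inside $\Sigma$ and translates those on its boundary, so $U^g$ has the same law as $U$. By clause 4, (\ref{eq:term}) is unchanged if $Q_0$ is replaced by $Q_0^g$. The average of $Q_0^g$ over the constant is zero.

Consider a long term, and let $s=\sum r_i$. Every examined link lies on the boundary of one of the rectangles. So at most $C(k+1+s)$ links were examined, and the same expression bounds the diameter of the connected set $\Sigma$. Here and in the rest of the proof $c$ and $C$ are absolute. Hence $s\ge s_0:=cn/L-C(k+1)$. By lemma \ref{lem:step} the term is at most
\[
\epsilon^s\,4^{C(k+1+s)}\|O\|\,\|O'\|\,\|\psi_1\|^2
\]
in absolute value. A term is determined by the sequence of outcomes of its examinations, so at most $2^{C(k+1+s)}$ terms have a given $s$. For small $\epsilon$, the sum over $s\ge s_0$ is at most $C^{k+1}2^{-s_0}\|O\|\,\|O'\|\tr e^{-H}$.
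\end{proof}

\begin{cor}\label{cor:models}
At every positive temperature, $|\av{S_x^3S_y^3}|\le Ce^{-c|x-y|}$ uniformly over finite subsets of $\Z^2$, in each of the following models:
\begin{enumerate}
\item the Heisenberg model $\sum J_{xy}\mathbf S_x\cdot\mathbf S_y$ with any spin and any bounded finite range couplings, of arbitrary signs;
\item the Hubbard model with bounded finite range hopping, and any on-site interaction and chemical potential.
\end{enumerate}
The constants are uniform when the inverse temperature is bounded.
\end{cor}

\begin{proof}
Move the origin to $x$ and take $O=S_x^3$, $O'=S_y^3$. In the second case let $\mathcal A_E$ be the algebra of even polynomials in the fermion operators of $E$.
\end{proof}

\subsection{The free energy of the ferromagnet}

Fix a spin $S\in\{\frac12,1,\frac32,\dotsc\}$. For finite $\Lambda\subset\Z^2$ let
\[
H_\Lambda=\sum_{x\sim y}(S^2-\mathbf S_x\cdot\mathbf S_y),\qquad
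Z_\Lambda(\beta,h)=\tr\exp\Big(-\beta H_\Lambda+h\sum_xS_x^3\Big),
\]
the first sum being over the edges of $\Lambda$. From now on $\av\cdot$ is the corresponding Gibbs state.

\begin{thm}\label{thm:analytic}
For every $S$ and $\beta_0<\infty$ there is $c>0$ such that the following hold for all finite $\Lambda\subset\Z^2$.
\begin{enumerate}
\item $Z_\Lambda(\beta,h)\ne0$ for all complex $\beta$ within distance $c$ of $[0,\beta_0]$ and all $h$ with $|\im h|<c$.
\item If $\beta\in[0,\beta_0]$, $h\in\R$, and $O,O'$ are any observables whose supports have at most $k$ sites and are at distance $d$, then
\[
|\av{OO'}-\av O\av{O'}|\le C(S,\beta_0,k)\|O\|\,\|O'\|e^{-cd}.
\]
\end{enumerate}
Further, the limit of $|\Lambda|^{-1}\log Z_\Lambda(\beta,h)$ along growing squares is real analytic on $(0,\infty)\times\R$.
\end{thm}

The issue is $h=0$. For $h\ne0$ such statements follow from the Lee--Yang theorem by the method of Lebowitz and Penrose \cite{LP68,PL74}. We show that the Lee--Yang zeros stay away from $h=0$, after which their method applies there too.

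Let $N=\sum_x(S-S_x^3)$, which commutes with $H_\Lambda$, and let
\[
\Xi(\beta,z)=\tr(e^{-\beta H_\Lambda}z^N),\qquad\text{so that}\qquad Z_\Lambda=e^{hS|\Lambda|}\,\Xi(\beta,e^{-h}).
\]
This is a polynomial in $z$ of degree $2S|\Lambda|$, with $\Xi(\beta,0)=1$. Realise each spin as the symmetric subspace of $2S$ spins $\frac12$, which we call qubits. Each qubit has the basis $0$ (up) and $1$ (down). Then $H_\Lambda=\frac12\sum(1-(jk))$, where $(jk)$ swaps qubits $j$ and $k$ at adjacent sites. Let $\rho$ be $e^{-\beta H_\Lambda}$ times the projection onto the symmetric subspaces. The next lemma is Asano's theorem \cite{A70}. We recall the proof, since we need this particular form.

\begin{lem}\label{lem:asano}
Let $\beta\ge0$. For each qubit $j$ let $M^j$ be a $2\times2$ matrix with $|M^j_{00}|>|M^j_{01}|+|M^j_{10}|+|M^j_{11}|$. Then $\tr(\rho\bigotimes_jM^j)\ne0$.
\end{lem}

\begin{proof}
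Call an operator $W$ good if its symbol $\sum_{\alpha,\alpha'}W_{\alpha\alpha'}v^\alpha w^{\alpha'}$ has no zeros in the open unit polydisc. If $a+bv+b'w+dvw$ has no zeros in the bidisc then $a+dz$ has none in the disc, as one sees by setting $v=w$ and considering the product of the roots. Applying this contraction to each qubit, letting $z\to1$ and using Hurwitz's theorem, we see that nonzero products and limits of good operators are good.

For $0<p<1$ the operator $1-p+p(jk)$ is good. Indeed, a zero of its symbol would give $v_j,v_k$ and $-1/w_j,-1/w_k$ a negative cross-ratio. The two pairs would then interlace on a circle, although the first lies in the unit disc and the second outside it. By the Trotter formula $\rho$ is a limit of products of such operators (for the projection, run the swaps within each site for a long time). So $\rho$ is good.

Finally, for $r<1$ close to $1$, each $M^j$ is a good matrix multiplied on both sides by $\operatorname{diag}(1,r)$. So the trace is obtained by contractions with $z=r$, and does not vanish.
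\end{proof}

A polynomial is \emph{stable} if it does not vanish when all variables have positive imaginary part. For the polynomial $\det(\operatorname{diag}(t)+W)$ with $W$ Hermitian, the next lemma is Gershgorin's theorem, with $a_j=W_{jj}$ and $b_{jk}=|W_{jk}|$. We imitate its proof by Gaussian elimination. The only input is the positivity of Rayleigh differences, familiar from \cite{B07}.

\begin{lem}\label{lem:gersh}
Let $q(t)=\sum_{I\subset\{1,\dotsc,n\}}a_I\prod_{j\notin I}t_j$ be stable, with real coefficients and $a_\emptyset=1$. Then $a_ja_k\ge a_{jk}$ for $j\ne k$. Put $b_{jk}=\sqrt{a_ja_k-a_{jk}}$. If $a_j>\sum_{k\ne j}b_{jk}$ for all $j$, then $q(0)>0$.
\end{lem}

\begin{proof}
Differentiating, or giving a variable a real value, preserves stability unless the result is identically zero (by the theorems of Gauss--Lucas and Hurwitz). Differentiating in all variables but two shows that $(t_j+a_j)(t_k+a_k)-(a_ja_k-a_{jk})$ is stable. Every negative number is a product of two points of the upper half plane, so the first claim follows.

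For the second we use induction, the case $n=1$ being trivial. For real $d\ne0$, substitute $t_n=d-a_n$ and divide by $d$. This gives a stable $q'$ of the same form in $n-1$ variables, with $a'_I=a_I+(a_{I\cup\{n\}}-a_na_I)/d$. Hence
\[
a'_j=a_j-\frac{b_{jn}^2}d,\qquad(b'_{jk})^2=b_{jk}^2+\frac{e_{jk}}d+\frac{b_{jn}^2b_{kn}^2}{d^2},
\]
for some $e_{jk}$ independent of $d$. By the first claim the last expression is nonnegative for all $d$. So $|e_{jk}|\le2b_{jk}b_{jn}b_{kn}$, and $b'_{jk}\le b_{jk}+b_{jn}b_{kn}/|d|$. Now take $d=a_n>0$. For $j<n$,
\[
a'_j-\sum_{k\ne j,n}b'_{jk}\ge a_j-\sum_{k\ne j,n}b_{jk}-\frac{b_{jn}}{a_n}\sum_{k\ne n}b_{kn}\ge a_j-\sum_{k\ne j}b_{jk}>0.
\]
By induction, $q(0)=a_nq'(0)>0$.
\end{proof}

The last ingredient is the standard expansion at large field. For an observable $O$ put $F_O(z)=\tr(e^{-\beta H_\Lambda}Oz^N)/\Xi(\beta,z)$. Below, constants may depend on $S$ and $\beta_0$, and $C$ also on $k$. We take $\|O\|=\|O'\|=1$.

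\begin{lem}\label{lem:cluster}
There is $z_0>0$ such that for complex $|\beta|\le\beta_0+1$ and $|z|\le z_0$, the function $\log\Xi$ is analytic, $|\log\Xi|\le C|\Lambda|$, and $|F_{OO'}-F_OF_{O'}|\le Ce^{-cd}$.
\end{lem}

\begin{proof}
Give each edge $e=xy$ its own coupling $\beta_e$, and let $H_e=S^2-\mathbf S_x\cdot\mathbf S_y$. Group the Taylor series of $\Xi/\tr z^N$ by the set of edges whose couplings appear. The contribution of a set factorises over its connected components. So this is the partition function of a gas of vertex-disjoint connected edge sets $E$.

We have $0\le H_e\le C(2S-S_x^3-S_y^3)$. So if all $|\beta_e|\le R$, then $\|\sum\beta_eH_e\|\le CRm$ on the eigenspace $N=m$. Take $|z|\le z_0=\frac13e^{-CR}$. Then on the $v\le2|E|$ vertices of $E$ the operator $z^N\exp(-\sum_{e\in E}\beta_eH_e)$ has trace norm at most $2^v$, while $|\tr z^N|\ge2^{-v}$. By Cauchy's estimate the weight of $E$ is at most $(16|\beta|/(R-|\beta|))^{|E|}$. For large $R$ this is at most $\epsilon^{|E|}$ with $\epsilon$ as small as we like. Under this condition the cluster expansion of the logarithm converges, and the clusters of total size at least $d$ through a given site contribute at most $Ce^{-d}$ \cite{KP}. This gives the first two claims.

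For the third, insert $(1+sO)(1+s'O')$ in the trace, and treat the two supports as two more edges, with $|s|,|s'|$ small in terms of $k$. The same bounds apply. The quantity $F_{OO'}-F_OF_{O'}$ is the mixed derivative of the logarithm at $s=s'=0$, and only clusters joining the two supports contribute to it.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:analytic}]
Let first $\beta\in[0,\beta_0]$. By lemma \ref{lem:asano} and the symmetry that flips all spins, the zeros of $\Xi(\beta,\cdot)$ lie on the unit circle. The normalised diagonal of $\rho$ is a flip-invariant probability measure on signs $\sigma_j=\pm1$, one for each qubit. For real $s$ let
\[
q(t)=\mathbb E\prod_j(t_j+s+i\sigma_j).
\]
Its coefficients are real because odd moments vanish. It is stable by lemma \ref{lem:asano} with $M^j=\operatorname{diag}(t_j+s+i,t_j+s-i)$. In the notation of lemma \ref{lem:gersh}, $a_j=s$ and $b_{jk}^2=\mathbb E\sigma_j\sigma_k$. For qubits at different sites $x,y$ this equals $S^{-2}\av{S_x^3S_y^3}$ at $h=0$. So by corollary \ref{cor:models}, $\sum_kb_{jk}\le\Gamma$ for some $\Gamma=\Gamma(S,\beta_0)$. For $s>\Gamma$, lemma \ref{lem:gersh} gives
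\[
0\ne q(0)=\frac{(s+i)^{2S|\Lambda|}}{\Xi(\beta,1)}\,\Xi\Big(\beta,\frac{s-i}{s+i}\Big).
\]
These points, their conjugates and the point $1$ form an arc free of zeros, which does not depend on $\Lambda$ or $\beta$.

Let $\Omega$ be a thin convex open neighbourhood of $[0,1]$, at positive distance from the rest of the unit circle. Factoring $\Xi$ shows that $f=|\Lambda|^{-1}\log\Xi$ satisfies $|f|\le C$ on $[0,\beta_0]\times\Omega$. Let $\varphi$ map the unit disc conformally onto $\Omega$ with $\varphi(0)=0$, and expand
\[
f(\beta,\varphi(\zeta))=\sum_{m\ge1}f_m(\beta)\zeta^m.
\]
Then $|f_m|\le C$ on $[0,\beta_0]$. By lemma \ref{lem:cluster}, $f_m$ is analytic and bounded by $C^m$ for complex $|\beta|\le\beta_0+1$. By the two constants theorem, for every $\epsilon>0$ we have $|f_m|\le C(1+\epsilon)^m$ on a complex neighbourhood of $[0,\beta_0]$ that does not depend on $m$ or $\Lambda$. Since $\varphi^{-1}([0,1])$ is compact, the series defines a bounded analytic function on a fixed complex neighbourhood of $[0,\beta_0]\times[0,1]$. By the identity theorem it is a branch of $|\Lambda|^{-1}\log\Xi$ there. With the symmetry $h\mapsto-h$ this proves clause 1. The limit along squares exists for real parameters, so it is analytic by Vitali's theorem.

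For clause 2 let $\beta$ be real again. Let $|z|<1$, and let $O=\bigotimes_{j\in I}O_j$ be a product of single qubit operators of norm $1$. The polynomial
\[
(s_j)_{j\in I}\mapsto\frac1{\Xi(\beta,z)}\tr\Big(\rho\prod_{j\in I}(1+s_jO_j)\,z^N\Big)
\]
is affine in each variable and equals $1$ at the origin. By lemma \ref{lem:asano} it has no zeros when all $|s_j|<c(1-|z|)$. So it is bounded by $2^{|I|}$ on that polydisc, and its top coefficient is at most $C(1-|z|)^{-|I|}$. By linearity, and by spin flip for $|z|>1$, every observable $O$ of norm at most $1$ on at most $2k$ sites satisfies
\[
|F_O(z)|\le C\big|1-|z|\big|^{-C}\qquad(|z|\le2).
\]
The logarithm of the right hand side is integrable, and $F_O$ is analytic in a fixed neighbourhood of $\overline\Omega$. So the mean value inequality for $\log|F_O|$ gives $|F_O|\le C$ on $\Omega$. Thus $F_{OO'}-F_OF_{O'}$ is bounded by $C$ on $\Omega$, and by $Ce^{-cd}$ near $0$ (lemma \ref{lem:cluster}). By the two constants theorem it is at most $Ce^{-c'd}$ on $[0,1]$. This is clause 2 for $h\ge0$, and $h\le0$ follows by symmetry.
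\end{proof}

\subsection{A relation with T\'oth's conjecture}

We end by returning to the marbles. Run the interchange process on a finite $\Lambda\subset\Z^2$ until time $t$, and let $\alpha$ be the number of cycles. Let $\mathbb P_\theta$ be the law of the permutation reweighted by $\theta^\alpha$.

\begin{cor}\label{cor:cycles}
For every integer $\theta\ge2$ and every $t$ there are $c,C>0$, independent of $\Lambda$, such that
\[
\mathbb P_\theta(x\text{ and }y\text{ are in the same cycle})\le Ce^{-c|x-y|}.
\]
In particular, with probability tending to $1$ as $|\Lambda|\to\infty$, all cycles have length at most $C\log^2|\Lambda|$.
\end{cor}

\begin{proof}
Let permutations act on $(\mathbb C^\theta)^{\otimes\Lambda}$ and take $H=t\sum_{x\sim y}(1-(xy))$, so that $e^{-H}$ is the expected permutation. Let $G$ act on the first two coordinates of $\mathbb C^\theta$. The matrix $O=\operatorname{diag}(1,-1,0,\dotsc,0)$ averages to zero. A permutation $\tau$ has trace $\theta^\alpha$. For $x\ne y$, $\tr(O_xO_y\tau)$ equals $2\theta^{\alpha-1}$ if $x$ and $y$ share a cycle, and $0$ otherwise. Now apply theorem \ref{thm:decay}, and then a union bound over pairs.
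\end{proof}

For $\theta=2$ this shows that the magnetisation $m$ of \cite[\S3.2]{AK}, defined by $m^2=\mathbb E_2\sum_{\text{cycles}}(\text{length})^2$, is of order $\sqrt{|\Lambda|}$ on planar boxes at every fixed $t$.

Two questions are not settled here. T\'oth conjectured that the unweighted process, $\theta=1$, has only finite cycles on $\Z^2$. Our argument needs a Hilbert space on which $G$ acts, and says nothing in that case. Also, we gave no explicit bound on the correlation length of the ferromagnet, whose logarithm is predicted to be asymptotic to $2\pi S^2\beta$ \cite{Ta}.

\end{document}
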